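\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\Z{\mathbb Z}\def\N{\mathbb N}\def\R{\mathbb R}
\def\A{\mathcal A}\def\cH{\mathcal H}\def\cL{\mathcal L}
\def\be{\mathbf e}\def\fM{\mathfrak M}\def\fm{\mathfrak m}
\def\SL{{\rm SL}}\def\GL{{\rm GL}}\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}

\title{The asymptotic form of Zaremba's conjecture for almost all small multiples of an arbitrary integer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}Annotation.\end{center}

{\it\small
The number of reduced fractions $a/q$ with partial quotients at most $M$ is expected to be asymptotic to $c\,\varphi(q)q^{2\delta-2}$, where $\delta$ is the dimension of the corresponding Cantor set. For every integer $Q$ we prove this formula, with a power saving, for almost all multiples $q=kQ$ with $k\le Q^{\eps}$, provided $M\gg1/\eps$. For large $M$ this contains both the density one theorem of Bourgain and Kontorovich and the modular form of Zaremba's conjecture. The only deep tool is Selberg's $3/16$ theorem. We also show that every $Q$ divides a denominator of size $O(Q^4)$ with partial quotients $1$ and $2$.
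}

\section{Introduction}

A reduced fraction $a/q\in(0,1)$ has a unique expansion $a/q=[0;b_1,\dots,b_n]$ with $b_n\ge2$. Fix a finite alphabet $\A\subset\N$, $|\A|\ge 2$, and let $Z(q)$ be the number of $a$ for which all $b_j$ lie in $\A$. Let $\delta=\delta_\A$ be the Hausdorff dimension of the set of irrationals with all partial quotients in $\A$, and write $[M]=\{1,\dots,M\}$. Hensley \cite{H89,H92,H96} proved that
\begin{equation}\label{hensley}
\sum_{q\le N}Z(q)\asymp_\A N^{2\delta},\qquad 1-\delta_{[M]}\asymp 1/M .
\end{equation}
Zaremba \cite{Z} conjectured that $Z(q)>0$ for all $q\ge2$ if $\A=[5]$, and Hensley \cite{H96} that $\A=[2]$ suffices for large primes. Behind both conjectures is the expectation that the fractions in \eqref{hensley} are shared evenly among the denominators, see \cite{K}. For $\A\supseteq[2]$, once the local densities are included, this means that
\begin{equation}\label{conj}
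Z(q)\sim Z^*(q):=c_\A\,\varphi(q)\,q^{2\delta-2}.
\end{equation}
The constant $c_\A>0$ is defined in \eqref{cA} below.

Two weaker forms of Zaremba's conjecture have been studied by different methods. In the first one averages over $q$. The following result is due to Bourgain and Kontorovich \cite{BK}.

\begin{theorem}\label{t:BK}
If $\A=[50]$, then $Z(q)>0$ for a set of $q$ of density one.
\end{theorem}

Huang \cite{Hu} replaced $50$ by $5$, Kan \cite{Kan} obtained a positive proportion for $4$, and the results of \cite{MOW} give a power saving in the exceptional set.

In the second, modular, form one prescribes a large divisor of $q$. Improving on \cite{MS}, Shkredov \cite{S20} used growth in $\SL_2(\mathbb F_p)$ relative to the Borel subgroup to prove the following.

\begin{theorem}\label{t:S}
For any $\eps>0$ there is $M$ such that, for $\A=[M]$, every prime $p$ has a multiple $q=O(p^{1+\eps})$ with $Z(q)>0$.
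\end{theorem}

Recently Shkredov \cite{S26} announced Zaremba's conjecture, with a large bound in place of $5$, for a class of $q$ containing the primes, and Zhang \cite{Zh} announced it for all $q$. These papers do not give \eqref{conj}. The lower bound in \cite{S26} is $q^{2\delta_{[M]}-1-o(1)}$ for the alphabet $[100M]$. This is below the prediction by a power of $q$, and the correct order is left there as a problem. We do not use these two preprints.

Our main result bounds the error in \eqref{conj} on the multiples of an arbitrary integer.

\begin{theorem}\label{t:main}
There are absolute constants $c>0$ and $M_0$ such that for any finite $\A\supseteq[M_0]$, any integer $Q\ge1$ and any $K\ge1$ one has
\begin{equation}\label{main}
\frac1K\sum_{k\le K}\big|Z(kQ)-Z^*(kQ)\big|^2\ll_\A (KQ)^2K^{-c}.
\end{equation}
\end{theorem}

No relation between $K$ and $Q$ is assumed. Since $Z^*(q)=q^{1-O(1/M)}$ for $\A\supseteq[M]$, the estimate is already non--trivial when $K$ is a small power of $Q$.

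\begin{corollary}\label{c:main}
There are absolute constants $\kappa,C>0$ with the following property. Let $0<\eps\le1$, $M\ge C/\eps$, and let $\A\supseteq[M]$ be finite. Then for every $Q\ge1$ and $K\ge Q^\eps$,
\[
Z(kQ)=\big(1+O(K^{-\kappa})\big)\,c_\A\,\varphi(kQ)(kQ)^{2\delta-2}
\]
for all but $O_\A(K^{1-\kappa})$ integers $k\le K$.
\end{corollary}

The case $Q=1$ contains Theorem \ref{t:BK}, with a larger alphabet, but the point is the uniformity in $Q$. For $K=Q^\eps$ the set $\{kQ\}$ has fewer than $(KQ)^\eps$ elements, so the exceptional sets in \cite{BK,MOW} could contain all of it. In Theorem \ref{t:S} we may now take any modulus, almost any multiplier (a prime one, for example), and count the numerators asymptotically.

We use the circle method in the variable $k$. On the major arcs a continued fraction is cut into three blocks. The two outer blocks have size $\sqrt Q$ and map almost injectively to the projective line modulo $Q$; this observation is taken from \cite{S20}. The middle block has size only $K$, so the counting theorems of \cite{BGS,MOW}, which lose a power of the modulus, do not apply. Instead we prove a resolvent bound which has no such loss and holds in a strip independent of the alphabet. On the minor arcs we use the bilinear structure of the denominator, as in \cite{BK}. Divisibility by $Q$ splits the bilinear form over pairs of dual lattices, and within each pair the off--diagonal terms vanish identically.

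Our results fall short of the full conjectures in two ways. We do not prove \eqref{conj} for an individual $q$, and Theorem \ref{t:main} needs $\delta$ close to $1$ rather than Hensley's condition $\delta>1/2$. For the alphabet $[2]$ we have only the following elementary statement. For prime $Q$ and an unspecified exponent it was obtained in \cite{MS,S20}.

\begin{theorem}\label{t:12}
Let $\A=[2]$. Every integer $Q\ge1$ has a multiple $q=O(Q^4)$ with $Z(q)>0$.
\end{theorem}

The argument depends on the residue class being zero, which suggests a question.

\medskip
\noindent{\bf Problem.} {\it Does Corollary \ref{c:main} hold for the numbers $kQ+1$, or for the numbers $Q+k$, where $k\le Q^\eps$?}

\section{Definitions}

Put $e(x)=e^{2\pi ix}$ and $\be=(1,0)^T$. For $u,v\in\R^2$ we write $u\cdot v$ for the scalar product and $u\wedge v=u_1v_2-u_2v_1$. The principal congruence subgroup of $\SL_2(\Z)$ of level $m$ is $\Gamma(m)$.

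For a word $w=(b_1,\dots,b_n)\in\N^n$ let $\bar w$ be the reversed word, and put
\[
g_b=\begin{pmatrix}b&1\\1&0\end{pmatrix},\qquad
g_w=g_{b_1}\cdots g_{b_n}=\begin{pmatrix}q_n&q_{n-1}\\p_n&p_{n-1}\end{pmatrix},\qquad q(w)=q_n .
\]
Then $p_n/q_n=[0;b_1,\dots,b_n]$, $g_w^T=g_{\bar w}$, and
\[
q(w)q(w')\le q(ww')\le2q(w)q(w').
\]
Call a non--empty word {\it reduced} if its last letter is at least $2$. Thus $Z(q)$ counts the reduced words over $\A$ with $q(w)=q$. The primitive vector $g_w\be$ determines a reduced word $w$, and $g_w^T\be$ determines an arbitrary word up to two choices.

For $x\in[0,1]$ define $J_w$ and $h_w$ by $g_w(1,x)^T=J_w(x)\,(1,h_w(x))^T$. For $w\in\N^n$ we have
\[
q(w)\le J_w\le2q(w),\qquad |J_w'|\le J_w,\qquad |h_w'|=J_w^{-2}\le2^{1-n}.
\]
The intervals $I_w=h_w([0,1])$, $w\in\N^n$, have disjoint interiors, and their lengths lie between $q(w)^{-2}/2$ and $q(w)^{-2}$. Hence $\sum_{w\in\N^n} q(w)^{-2}\le2$. Also $\sum_{w\in\N^n} q(w)^{-3/2}\le\zeta(3/2)^n\le3^n$, and H\"older's inequality gives
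\begin{equation}\label{pressure}
\sum_{w\in\N^n}q(w)^{-2\sigma}\le2\cdot81^{n(1-\sigma)},\qquad 3/4\le\sigma\le1 .
\end{equation}

For a finitely supported $A:\Z\to\mathbb C$ put $S_A(\theta)=\sum_kA(k)e(k\theta)$. A hat denotes the Fourier transform on $\R$ or $\R^2$. Throughout, $s=\sigma+it$, $N=KQ$ and $B=1+\max\A$. Implied constants are absolute in Section \ref{s:transfer} unless indicated. After that section they may depend on $\A$, but never on $Q$ or $K$.

\section{Some facts about transfer operators}\label{s:transfer}

We use Selberg's theorem \cite{Se} in the form of property $(\tau)$, see \cite[Chapter 4]{L}.

\begin{theorem}\label{t:selberg}
Let $S$ be a finite generating set of $\Gamma(12)$. There is $c_0>0$ such that the following holds. If $\rho$ is a unitary representation of $\Gamma(12)$ which is trivial on some $\Gamma(12m)$ and has no non--zero invariant vectors, then $\max_{\gamma\in S}|\rho(\gamma)\xi-\xi|\ge c_0|\xi|$ for all $\xi$.
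\end{theorem}

\begin{lemma}\label{l:proj}
Let $\rho$ be a unitary representation of $\GL_2(\Z)$ which is trivial on some $\Gamma(m)$ and has no non--zero $\Gamma(12)$--invariant vectors. Then for any vector $\xi$ and any numbers $\lambda_w$ of modulus one, two of the three vectors
\[
\lambda_w\,\rho(g_w^T)\xi,\qquad w\in\{(1,1),(1,2),(2,1)\},
\]
are at distance $\gg|\xi|$ from each other.
\end{lemma}

\begin{proof}
Suppose that all three distances are at most $\alpha|\xi|$. The matrices
\[
(g_1g_1)^{-1}g_1g_2=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad
(g_1g_1)^{-1}g_2g_1=\begin{pmatrix}2&1\\-1&0\end{pmatrix}
\]
generate $\SL_2(\Z)$, and each of them moves $\xi$ to within $\alpha|\xi|$ of a unimodular multiple of $\xi$. The commutator subgroup of $\SL_2(\Z)$ contains $\Gamma(12)$. So each $\gamma\in S$ is a fixed word in these two matrices with both exponent sums zero. The unimodular factors cancel, and $|\rho(\gamma)\xi-\xi|\ll\alpha|\xi|$. By Theorem \ref{t:selberg}, $\alpha\gg1$.
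\end{proof}

Let $\rho$ be a unitary representation of $\GL_2(\Z)$ on a finite--dimensional space $\cH$. On $C^1([0,1],\cH)$, with the norm $\|f\|=\|f\|_\infty+\|f'\|_\infty$, define
\[
L_sf(x)=\sum_{b\in\A}(b+x)^{-2s}\rho(g_b)f(h_bx).
\]
Since the matrices $g_b$ are symmetric,
\begin{equation}\label{iterate}
L_s^nf(x)=\sum_{w\in\A^n}J_w(x)^{-2s}\rho(g_w^T)f(h_wx).
\end{equation}
Call $\rho$ {\it admissible} if $\cH=\ell^2_0(\Omega)$ is the space of functions with zero sum on a finite transitive $\GL_2(\Z)$--set $\Omega$ on which some $\Gamma(m)$ acts trivially.

\begin{proposition}\label{p:res}
There are absolute constants $\eta\in(0,1/8)$ and $M_0$ such that for any finite $\A\supseteq[M_0]$ the following holds in the strip $1-\eta\le\sigma\le2$.

$1)$ If $\rho$ is admissible, then $1-L_s$ is invertible and $\|(1-L_s)^{-1}\|\ll(1+|t|)^2$.

$2)$ If $\rho$ is the trivial one--dimensional representation, then $(1-L_s)^{-1}$ is meromorphic with at most one pole, which is simple, and the same bound holds for $|t|\ge1$.
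\end{proposition}

The first step of the proof is a version of Dolgopyat's $L^2$ argument \cite{D}, see also \cite{BV}. The second is in the spirit of the decoupling in the appendix to \cite{MOW}.

\begin{proof}
{\it Step 1: large $|t|$ and any $\rho$.} Put $\tau=|t|\ge2$, $n=\lceil\log_2\tau\rceil+1$ and $\|f\|_\tau=\|f\|_\infty+\tau^{-1}\|f'\|_\infty$. By \eqref{pressure}, the sums of $q(w)^{-2\sigma}$ and of $q(w)^{2-4\sigma}$ over the words of any given length $j\le3n$ are $\ll\tau^{O(\eta)}$. In particular, $\|L_s^j\|_\tau\ll\tau^{O(\eta)}$ for such $j$.

Let $\|f\|_\tau\le1$ and $G=L_s^nf$. For $w\in\A^n$ we have $|h_w'|\le1/\tau$, so the function $J_w^{-2\sigma}\rho(g_w^T)f\circ h_w$ and its derivative are $\ll q(w)^{-2\sigma}$. Put $y_w=q_{n-1}/q_n$. Then
\[
\Big(\log\frac{J_w}{J_{w'}}\Big)'(x)=\frac{y_w-y_{w'}}{(1+y_wx)(1+y_{w'}x)} .
\]
Expanding the square and integrating by parts, we get
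\[
\int_0^1|G|^2\,dx\ll\sum_{w,w'\in\N^n}\frac{q(w)^{-2\sigma}q(w')^{-2\sigma}}{1+\tau|y_w-y_{w'}|}.
\]
The point $y_w$ lies in $I_{\bar w}$, and $q(w)^{-2}\asymp|I_{\bar w}|\le1/\tau$. Comparison with an integral gives $\sum_wq(w)^{-2}(1+\tau|y_w-y|)^{-2}\ll1/\tau$ for every $y$. By the Cauchy--Schwarz inequality in $w$,
\[
\int_0^1|G|^2\,dx\ll\tau^{-1/2+O(\eta)}.
\]
For $w\in\N^{2n}$ we have $|h'_w|\le\tau^{-2}$, so $G$ varies by $O(\tau^{-1+O(\eta)})$ on $I_w$. Replacing $|G(h_wx)|$ by the mean of $|G|$ over $I_w$, we obtain
\[
\sum_{w\in\N^{2n}}q(w)^{-2\sigma}|G(h_wx)|
\ll\Big(\sum_wq(w)^{2-4\sigma}\int_0^1|G|^2\Big)^{1/2}+\tau^{-1+O(\eta)}
\ll\tau^{-1/4+O(\eta)}.
\]
This bounds $|L_s^{2n}G|$. It also bounds $\tau^{-1}|(L_s^{2n}G)'|$, because the terms containing $G'$ carry the factor $|h_w'|\le\tau^{-2}$. Thus $\|L_s^{3n}\|_\tau\le1/2$ if $\eta$ is small and $\tau\ge t_0$, where $t_0$ is absolute. Summing the Neumann series gives $\|(1-L_s)^{-1}\|_\tau\ll\tau$, and hence $\|(1-L_s)^{-1}\|\ll\tau^2$. We now fix $t_0$; decreasing $\eta$ later does no harm.

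\smallskip
From now on $|t|\le t_0$. For $\sigma\ge1+\eta$ we have $\|L_s^n\|\ll2^{-\eta n}$, and there is nothing to prove. Let $\cL_s$ be the operator with the full alphabet $\N$. Uniformly in $\rho$,
\begin{equation}\label{perturb}
\|L_s-\cL_s\|\ll M_0^{-1/2},\qquad \|\cL_s-\cL_{1+it}\|\ll|\sigma-1|\qquad(|\sigma-1|\le1/4).
\end{equation}
So for $1)$ it is enough to show that $\|(1-\cL_{1+it})^{-1}\|\ll1$.

Conjugating $\cL_{1+it}$ by the Gauss density $1/(1+x)$, we get an operator $P$ with
\[
P^nf(x)=\sum_{w\in\N^n}\mu_w(x)J_w(x)^{-2it}\rho(g_w^T)f(h_wx),
\]
where $\sum_w\mu_w=1$, $\mu_w\asymp q(w)^{-2}$ and $|\mu_w'|\le4\mu_w$. With $C_1=4+2t_0$ this gives
\begin{equation}\label{LY}
\|P^nf\|_\infty\le\|f\|_\infty,\qquad \|(P^nf)'\|_\infty\le C_1\|f\|_\infty+2^{1-n}\|f'\|_\infty .
\end{equation}
Write $\cH=\cH_0\oplus\cH_1$, where $\cH_0$ consists of the $\Gamma(12)$--invariant vectors and $\cH_1=\cH_0^\perp$. Both summands are subrepresentations, and we treat them separately.

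\smallskip
{\it Step 2: the space $\cH_1$.} Suppose that $\|f\|_\infty\le1$ and $\|f'\|_\infty\le4C_1$. Write $w\in\N^n$ as $w'w''$, where $w''$ has two letters. Then
\[
\rho(g_w^T)f(h_wx)=\rho(g_{w''}^T)\,\xi_{w'}+O(2^{-n}),\qquad \xi_{w'}=\rho(g_{w'}^T)f(h_{w'}0).
\]
For fixed $w'$, each of the three words $w''$ of Lemma \ref{l:proj} carries a proportion $\gg1$ of $\sum_{w''}\mu_{w'w''}(x)$. By that lemma and the parallelogram law, $\|P^nf\|_\infty\le1-c_1+O(2^{-n})$ with an absolute $c_1>0$. Take $n$ to be a large absolute constant. In view of \eqref{LY}, $P^n$ is then a uniform strict contraction in the norm $\max\{\|f\|_\infty,\|f'\|_\infty/(4C_1)\}$. Hence $\|(1-P)^{-1}\|\ll1$.

\smallskip
{\it Step 3: the space $\cH_0$ and the trivial representation.} We have $\cH_0\cong\ell_0^2(\Gamma(12)\backslash\Omega)$, and the finite group $\GL_2(\Z)/\Gamma(12)$ acts transitively on $\Gamma(12)\backslash\Omega$. So only finitely many representations occur. For each of them, \eqref{LY} and Hennion's theorem \cite{He} show that the essential spectral radius of $P$ is at most $1/2$. Thus $1-P$ is invertible unless $Pf=f$ for some $f\ne0$.

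Take such an $f$. If $|f|$ is maximal at $x_0$, then it is maximal at all the points $h_wx_0$. These are dense, so $|f|$ is constant. By strict convexity,
\begin{equation}\label{rigid}
J_w(x)^{-2it}\rho(g_w^T)f(h_wx)=f(x)\qquad\text{for all }w\text{ and }x.
\end{equation}
At the fixed points of $h_1$ and $h_2$ this says that $((1+\sqrt5)/2)^{2it}$ and $(1+\sqrt2)^{2it}$ are eigenvalues of operators of finite order. The two bases are multiplicatively independent, so $t=0$. Next, applying \eqref{rigid} to long words $w=(1,\dots,1)$ with $\rho(g_w)=1$, we see that $f$ is constant. Its value is fixed by $g_1$ and $g_2$, which generate $\GL_2(\Z)$. This is impossible in $\cH_0$, and compactness in $t$ finishes the proof of $1)$.

For the trivial representation the same argument shows that $1-\cL_{1+it}$ is invertible for $t\ne0$. It is classical that $1$ is a simple isolated eigenvalue of the Gauss--Kuzmin operator $\cL_1$, and that it continues to an analytic eigenvalue $\lambda(s)$ with $\lambda'(1)\ne0$, see \cite{BV}. By \eqref{perturb}, analytic perturbation theory and Rouch\'e's theorem, for large $M_0$ the function $(1-L_s)^{-1}$ has exactly one pole in a small fixed disc around $1$, and this pole is simple. Outside the disc we use \eqref{perturb} as before. This proves $2)$.
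\end{proof}

For the trivial representation, \eqref{iterate} gives
\[
D_0(s):=\sum_qZ(q)q^{-2s}=\sum_{b\in\A,\ b\ge2}b^{-2s}\big((1-L_s)^{-1}1\big)(1/b).
\]
By \eqref{hensley} we may assume that $\delta>1-\eta$, and $D_0(\sigma)\to+\infty$ as $\sigma\downarrow\delta$. So $\delta$ is the only pole of $D_0$ in the strip, it is simple, and
\begin{equation}\label{cA}
c_\A:=\frac{\pi^2}{3}\operatorname*{Res}_{s=\delta}D_0(s)>0 .
\end{equation}
On the line $\sigma=1-\eta$ we have $D_0(s)\ll_\A(1+|t|)^2$.

\section{Multipliers in arithmetic progressions}

In this section and the next, $\A\supseteq[M_0]$ and $K$ is sufficiently large in terms of $\A$.

\begin{proposition}\label{p:major}
Let $r\ge1$ and $j$ be integers, and let $F$ be a smooth function supported in $[1/2,3]$. Then
\[
\sum_{k\equiv j\ ({\rm mod}\ r)}\big(Z(kQ)-Z^*(kQ)\big)F(k/K)\ll r\,\|F\|_{C^5}\,NK^{1-2\eta}.
\]
\end{proposition}

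\begin{proof}
Put $m=Qr$. Let $\Omega$ be the set of primitive vectors in $(\Z/m\Z)^2$, taken up to multiplication by units $\lambda\equiv1\pmod r$. It is a transitive $\GL_2(\Z)$--set, and we let $\rho$ be the admissible representation on $\ell^2_0(\Omega)$.

For a primitive $u\in\Z^2$ let $\chi_u$ be the characteristic function of
\[
\{\omega\in\Omega:\ \omega\cdot u\equiv jQ\pmod m\}.
\]
It is well defined because $\lambda jQ\equiv jQ\pmod m$. The congruence has $m\prod_{p\mid(jQ,m)}(1-1/p)\le r\varphi(Q)$ primitive solutions. The $\varphi(m)/\varphi(r)\ge\varphi(Q)$ scalars $\lambda$ act freely on them. Hence $\chi_u$ is supported on at most $r$ points. Its mean value is
\begin{equation}\label{nu}
\nu=\frac1m\prod_{p\mid(jQ,m)}\Big(1-\frac1p\Big)\prod_{p\mid m}\Big(1-\frac1{p^2}\Big)^{-1}\ll\frac1Q .
\end{equation}

Take a reduced word $w$ over $\A$ with $q(w)\ge N/2$. Let $w_1$ be its shortest non--empty prefix with $q(w_1)\ge\sqrt Q$, and $w_3$ its shortest non--empty suffix with $q(w_3)\ge\sqrt Q$. Both continuants are at most $B\sqrt Q$. As $K$ is large, the two pieces do not overlap, and $w=w_1w_2w_3$. Conversely, any such minimal prefix $w_1$, any word $w_2$ over $\A$ and any such minimal reduced suffix $w_3$ form a reduced word with this decomposition. Put
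\[
v=g_{w_1}^T\be,\qquad u=g_{w_3}\be=u_1(1,x_u)^T .
\]
Then
\[
q(w)=(g_{w_2}^Tv)\cdot u=u_1\,J_{w_2}(x_u)\,\big(v_1+v_2h_{w_2}(x_u)\big).
\]
Let $\xi_v\in\ell_0^2(\Omega)$ be the characteristic function of the class of $v$, minus its mean. Put
\[
f_s(x)=\sum_{w_1}(v_1+v_2x)^{-2s}\xi_v,\qquad G_s=(1-L_s)^{-1}f_s .
\]
By \eqref{iterate}, for $\sigma>1$,
\begin{equation}\label{D}
D(s):=\sum_{w=w_1w_2w_3}q(w)^{-2s}\big(1_{q(w)\equiv jQ\ ({\rm mod}\ m)}-\nu\big)
=\sum_{w_3}u_1^{-2s}\langle G_s(x_u),\chi_u\rangle .
\end{equation}
By Proposition \ref{p:res} the right--hand side is analytic for $1-\eta\le\sigma\le2$.

A lattice of index $Q$ contains only $O(1)$ primitive vectors of $\Z^2$ from the square $[0,B\sqrt Q]^2$. Indeed, two distinct such vectors satisfy $|v\wedge v'|\ge Q$, so the angle between them is $\gg1$. It follows that each class in $\Omega$ comes from $O(1)$ words $w_1$, and that each point of $\Omega$ lies in the support of $O(1)$ functions $\chi_u$. There are $O(Q)$ words $w_1$ and $O(Q)$ words $w_3$. Therefore
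\[
\|f_s\|\ll(1+|t|)\,Q^{1/2-\sigma},\qquad \Big|\sum_{w_3}\chi_u\Big|_{\ell^2(\Omega)}\ll(rQ)^{1/2}.
\]
Substitute $G_s(x_u)=G_s(0)+\int_0^11_{x<x_u}G_s'(x)\,dx$ into \eqref{D}. Since $\chi_u\ge0$ and $u_1\ge\sqrt Q$, we get
\[
|D(s)|\le\|G_s\|\,Q^{-\sigma}\Big|\sum_{w_3}\chi_u\Big|_{\ell^2(\Omega)}\ll r\,(1+|t|)^3Q^{1-2\sigma}.
\]

Put $\tilde F(s)=\int F(x)x^{2s-1}dx$. Then $\tilde F(s)\ll\|F\|_{C^5}(1+|t|)^{-5}$ in the strip, and $F(x)=\frac1{\pi i}\int_{(2)}\tilde F(s)x^{-2s}ds$. Apply this with $x=q/N$ to the series $D+\nu D_0$ and move the contour to $\sigma=1-\eta$. Since $N^{2-2\eta}Q^{2\eta-1}=NK^{1-2\eta}$, formulas \eqref{cA} and \eqref{nu} give
\begin{equation}\label{Zprog}
\sum_{k\equiv j\ ({\rm mod}\ r)}Z(kQ)F(k/K)=\frac6{\pi^2}\,c_\A\,\nu\,\tilde F(\delta)N^{2\delta}+O\big(r\|F\|_{C^5}NK^{1-2\eta}\big).
\end{equation}

It remains to evaluate the same sum for $Z^*$. We have
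\begin{equation}\label{model}
Z^*(kQ)=c_\A N^{2\delta-1}\Big(\frac kK\Big)^{2\delta-1}\frac{\varphi(Q)}Q\sum_{d\mid k,\ (d,Q)=1}\frac{\mu(d)}d ,
\end{equation}
where $\mu$ is the M\"obius function. The conditions $d\mid k$ and $k\equiv j\pmod r$ define one class modulo $[d,r]$ if $(d,r)\mid j$, and none otherwise. For $d\le3K$ we replace the sum over $k$ by an integral, with error $O(\|F\|_{C^1})$, and then complete the sum over $d$. Comparison of Euler factors shows that
\[
\frac{\varphi(Q)}Q\sum_{(d,Q)=1,\ (d,r)\mid j}\frac{\mu(d)}{d\,[d,r]}
=\frac1r\prod_{p\mid(jQ,m)}\Big(1-\frac1p\Big)\prod_{p\nmid m}\Big(1-\frac1{p^2}\Big)=\frac6{\pi^2}\,Q\nu .
\]
So we obtain the main term of \eqref{Zprog}, with error $O(\|F\|_{C^1}N\log K)$. This completes the proof.
\end{proof}

\section{Minor arcs and dual lattices}

Put $R=K^{\eta/5}$. For $T\ge1$ let $\fM(T)$ be the set of $\theta\in\R/\Z$ lying within $T/K$ of a fraction with denominator at most $T$, and let $\fm(T)$ be its complement. Fix a smooth function $W:\R\to[0,1]$ which is supported in $[1/2,3]$ and equals $1$ on $[1,2]$. Put
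\[
A(k)=W(k/K)Z(kQ),\qquad A^*(k)=W(k/K)Z^*(kQ).
\]

\begin{proposition}\label{p:minor}
We have $\displaystyle\int_{\fm(R)}\big(|S_A|^2+|S_{A^*}|^2\big)\,d\theta\ll N^2K/R$.
\end{proposition}

\begin{proof}
Define $X$ and $Y$ by $Y^2=QR/18$ and $XY=N$, so that $X\ge Y$. Let $w_1$ run over the words over $\A$ with $q(w_1)\ge X$ which have no proper prefix with this property. Let $w_2$ run over the reduced words over $\A$ with $q(w_2)\le3Y$. Let $A_0(k)$ be the number of such pairs with $q(w_1w_2)=kQ$.

We have $q(w_1)\le BX<N/2$. Hence $A_0(k)\le Z(kQ)\le kQ$, with $A_0(k)=Z(kQ)$ for $K/2\le k\le3K$, and $A_0$ is supported on $k\ll K$. We first show that
\begin{equation}\label{A0}
I:=\int_{\fm(R/2)}|S_{A_0}|^2\,d\theta\ll N^2K/R .
\end{equation}

Put $C(k)=\int_{\fm(R/2)}\overline{S_{A_0}(\theta)}\,e(k\theta)\,d\theta$, so that $I=\sum_kA_0(k)C(k)=\sum_k|C(k)|^2$. Write $q(w_1w_2)=v\cdot u$ with $v=g_{w_1}^T\be\in[0,BX]^2$ and $u=g_{w_2}\be\in[0,3Y]^2$. Let $U$ be the set of these $u$. Each $u$ occurs once and each $v$ at most twice.

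A primitive vector $v$ lies in the lattice $\Lambda=\Z v+Q\Z^2$ of index $Q$. Let $\Lambda^*$ be the dual lattice and put $\Lambda^\perp=Q\Lambda^*$. This is again a sublattice of $\Z^2$ of index $Q$, and $Q\mid v\cdot u$ exactly when $u\in\Lambda^\perp$. A primitive $u$ belongs to $\Lambda^\perp$ for only one such $\Lambda$, namely $\{v: Q\mid v\cdot u\}$.

Choose a Schwartz function $\psi\ge0$ on $\R^2$ with $\psi\ge1$ on $[0,B]^2$ and $\widehat\psi$ supported in the unit disc. By the Cauchy--Schwarz inequality in $v$,
\begin{equation}\label{CS}
I^2\ll X^2\sum_\Lambda\ \sum_{u,u'\in U\cap\Lambda^\perp}\ \sum_{v\in\Lambda}\psi\Big(\frac vX\Big)\,C\Big(\frac{v\cdot u}Q\Big)\overline{C\Big(\frac{v\cdot u'}Q\Big)} .
\end{equation}

We claim that the inner sum vanishes when $u\ne u'$. It is an integral, over $\theta,\theta'\in\fm(R/2)$, of multiples of
\[
\sum_{v\in\Lambda}\psi\Big(\frac vX\Big)e\Big(\frac{v\cdot(\theta u-\theta'u')}Q\Big)
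=\frac{X^2}Q\sum_{z\in\Lambda^\perp}\widehat\psi\Big(\frac XQ(z-\theta u+\theta'u')\Big),
\]
where we used Poisson summation. A non--zero term requires $|z-\theta u+\theta'u'|\le Q/X$. The vectors $z,u,u'$ all lie in $\Lambda^\perp$, so $a=(z\wedge u')/Q$ and $d=(u\wedge u')/Q$ are integers. Moreover $d\ne0$, since $u$ and $u'$ are distinct primitive vectors with non--negative coordinates. Taking the wedge product with $u'$, we find
\[
1\le|d|\le\frac{9Y^2}Q=\frac R2,\qquad |a-\theta d|\le\frac{|u'|}X\le\frac{5Y}X=\frac{5R}{18K}.
\]
Thus $\theta\in\fM(R/2)$, a contradiction. This proves the claim.

Now let $u=u'$. The integer points on a line $v\cdot u=kQ$ are spaced $|u|$ apart, so the inner sum in \eqref{CS} is $\ll(X/|u|)\,I$. Each $u$ appears for only one $\Lambda$, and $\sum_{u\in U}1/|u|\ll Y$. Hence $I\ll X^3Y=N^3/Y^2\ll N^2K/R$, which is \eqref{A0}.

Next, $S_A(\theta)=\int\widehat W(\beta)S_{A_0}(\theta+\beta/K)\,d\beta$. If $\theta\in\fm(R)$ and $|\beta|\le R/2$, then $\theta+\beta/K\in\fm(R/2)$. By Minkowski's inequality and the trivial bound $\|A_0\|_2\ll NK^{1/2}$,
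\[
\|S_A\|_{L^2(\fm(R))}\ll I^{1/2}+NK^{1/2}\int_{|\beta|>R/2}|\widehat W(\beta)|\,d\beta\ll N(K/R)^{1/2}.
\]

Finally, consider $A^*$. Put $W_1(x)=W(x)x^{2\delta-1}$ and
\[
T_d(\theta)=\sum_{k\equiv0\ ({\rm mod}\ d)}W_1(k/K)e(k\theta)=\frac Kd\sum_{a\in\Z}\widehat{W_1}\big(K(a/d-\theta)\big).
\]
By \eqref{model}, $|S_{A^*}|\ll N\sum_d|T_d|/d$. For every $d$ we have $\|T_d\|_\infty\ll K/d$ and $\|T_d\|_2^2\ll K/d$. For $d\le R$ the second formula gives $\int_{\fm(R)}|T_d|\ll R^{-1}$, and so $\int_{\fm(R)}|T_d|^2\ll K/(dR)$. Therefore
\[
\|S_{A^*}\|_{L^2(\fm(R))}\ll NK^{1/2}\Big(R^{-1/2}\sum_{d\le R}d^{-3/2}+\sum_{d>R}d^{-3/2}\Big)\ll N(K/R)^{1/2},
\]
as required.
\end{proof}

\section{Applications to Zaremba's conjecture}

\begin{proof}[Proof of Theorem \ref{t:main}]
We take $c=\eta/5$. By dyadic summation it is enough to treat the range $K\le k\le2K$. We may assume that $K$ is large in terms of $\A$, since otherwise the bounds $Z(q),Z^*(q)\ll q$ suffice.

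Put $E=A-A^*$. Let $\theta=a/r+\beta/K$ with $r\le R$ and $|\beta|\le R$. Split $S_E(\theta)$ into residue classes modulo $r$ and apply Proposition \ref{p:major} with $F(x)=W(x)e(\beta x)$. This gives $S_E(\theta)\ll R^7NK^{1-2\eta}$. The set $\fM(R)$ has measure $O(R^3/K)$. By Parseval's identity and Proposition \ref{p:minor},
\[
\sum_k|E(k)|^2\ll R^{17}N^2K^{1-4\eta}+N^2K/R\ll N^2K^{1-\eta/5}.
\]
Since $W=1$ on $[1,2]$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Put $\kappa=c/7$. We have $N\le K^{2/\eps}$, and $1-\delta\ll1/M$ by \eqref{hensley}. So $N^{2-2\delta}\le K^{\kappa/2}$ if $C$ is large. Since $q/\varphi(q)\ll\log\log(10q)$, it follows that
\[
Z^*(kQ)\gg NK^{-2\kappa}\qquad\text{for }K^{1-\kappa}\le k\le K.
\]
By \eqref{main}, the number of such $k$ with $|Z(kQ)-Z^*(kQ)|>K^{-\kappa}Z^*(kQ)$ is $\ll K^{1-c+6\kappa}=K^{1-\kappa}$.
\end{proof}

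\begin{proof}[Proof of Theorem \ref{t:12}]
There are $P=Q\prod_{p\mid Q}(1+1/p)$ lattices of the form $\Z u+Q\Z^2$ with $u$ primitive. Choose $n$ with $P<2^n\le2P$. Consider the $2^n$ words made of $n$ blocks, each equal to $12$ or $21$, followed by one letter $2$. By the pigeonhole principle two of them, $w$ and $w'$, give vectors $u=g_w\be$ and $u'=g_{w'}\be$ in the same lattice. Then $Q\mid u\wedge u'$.

Interchanging the two words if necessary, write $w=\gamma\,12\,\alpha$ and $w'=\gamma\,21\,\beta$, where $\gamma$ consists of whole blocks. Here $\alpha$ and $\beta$ end in $2$. Direct calculation gives
\[
(g_1g_2)^T\begin{pmatrix}0&1\\-1&0\end{pmatrix}g_2g_1=-\begin{pmatrix}3&1\\2&1\end{pmatrix}=-g_1g_2 .
\]
Hence $|u\wedge u'|=q(\bar\alpha\,12\,\beta)$ is the continuant of a reduced word over $[2]$. Both $g_1g_2$ and $g_2g_1$ have norm at most $\sqrt{15}$. So this multiple of $Q$ is at most $|u||u'|\le5\cdot15^n\ll P^{\log_215}\ll Q^4$.
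\end{proof}

\end{document}
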